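\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\bu}{\bar u}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}

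\title[The Prandtl equation with non-monotonic inflow]
{Well-posedness of the Prandtl equation\\ with non-monotonic inflow data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unsteady Prandtl equation with prescribed inflow is locally well-posed in the streamwise variable for data of Gevrey class $2$ in time. The inflow profile is positive and has positive wall shear, but it may be large and have arbitrary critical points. We treat time-periodic flows, whose linearization G\'erard-Varet and Nguyen proved ill-posed in Sobolev spaces, and the mixed problem on a time interval of any length. The index $2$ is sharp for Lipschitz dependence on the data.
\end{abstract}

\maketitle

\section{Introduction}

We consider the unsteady Prandtl equation on a plate $0<x<L$ with prescribed inflow:
\begin{equation}\label{Pr}
\left\{\begin{aligned}
&\pa_tu+u\pa_xu+v\pa_yu-\pa_y^2u+\pa_xp=g,\qquad \pa_xu+\pa_yv=0,\qquad y>0,\\
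&u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to\infty}u=U(t,x),\\
&u|_{x=0}=u_0(t,y).
\end{aligned}\right.
\end{equation}
Here $(u,v)$ is the velocity in the layer and $g$ is a body force, possibly zero. The outer flow $U>0$ and the pressure are given, with $\pa_tU+U\pa_xU+\pa_xp=0$. The system goes back to Prandtl \cite{P}, and \cite{OS} is the standard reference. We study two classical forms of it. In the \emph{periodic problem}, $t\in\T=\R/2\pi\mathbb Z$. In the \emph{mixed problem}, $0<t<T$ and $u|_{t=0}=u_{\rm in}$ is also prescribed.

The term $v\pa_yu$ loses a tangential derivative. The existing theory overcomes this in three settings.\smallskip

$\bullet$ For steady flows, Oleinik \cite{O} solved \eqref{Pr} on a short plate when $u_0>0$ for $y>0$ and $\pa_yu_0(0)>0$. No monotonicity is needed.\smallskip

$\bullet$ For unsteady flows with inflow, the theory assumes $\pa_yu>0$. Local classical solutions are due to Oleinik, see \cite{OS}. Xin and Zhang \cite{XZ} obtained global weak solutions for favorable pressure, and Jia, Lei and Yuan \cite{JLY} recently obtained global classical solutions for $U=1$.\smallskip

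$\bullet$ For the Cauchy problem with $x\in\T$ or $\R$, there is no inflow boundary. Monotonic data are treated in Sobolev spaces in \cite{AWXY,MW,ZW}, and analytic data in \cite{SC}. Non-degenerate critical points cause ill-posedness in Sobolev spaces \cite{GD}, but they are allowed in Gevrey classes \cite{GM,CWZ,LY}. Dietert and G\'erard-Varet \cite{DG} reached Gevrey class $2$ with no structural assumption, and Li, Masmoudi and Yang \cite{LMY} extended this to three dimensions.\smallskip

The freedom of the steady theory does not carry over to smooth unsteady data. G\'erard-Varet and Nguyen \cite{GN} linearized the periodic problem around a positive non-monotonic shear flow, and found smooth inflow data for which it has no solution. Their quasimodes grow like $e^{c\sqrt\om x}$, where $\om$ is the time frequency; see also \cite{Di}. To our knowledge, no general existence theorem is available for either problem when the inflow is time-dependent and non-monotonic.

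Our purpose is to prove such a theorem at the regularity that this growth rate permits. For $s\ge1$ and $0<\rho\le1$, let
\[
\|f\|_{G^s_{\rho,N}}=\sup_{j\ge0,\ |\alpha|\le N}\frac{\rho^j}{(j!)^s}\big\|e^{\rho y}\pa_t^j\pa^\alpha f\big\|_{L^\infty},
\]
where $\pa^\alpha$ acts in all variables. The factor $e^{\rho y}$ is omitted for functions of $(t,x)$. We write $f\in\cG$ if, for some $\rho$, $\|f\|_{G^2_{\rho,N}}<\infty$ for every $N$. Put $b(y)=1-e^{-y}$. A flow or a profile $u$ is \emph{attached} if
\[
u-U\in\cG,\qquad u|_{y=0}=0,\qquad u\ge cb\quad\text{for some }c>0.
\]
This imposes no sign on $\pa_yu$ away from the wall. An inflow $u_0$ is \emph{compatible} if \eqref{Pr} has a formal solution $\sum_{j\ge0}x^ju_j(t,y)/j!$ with smooth coefficients vanishing at $y=0$. This is necessary for the existence of a smooth solution.

\begin{theorem}\label{thm1}
Let $U,g\in\cG$ for $(t,x)\in\T\times[0,L_0]$, and let $u_0$ be attached and compatible. Then, for some $L>0$, the periodic problem has a unique attached solution on $\T\times[0,L]\times\R_+$.

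Moreover, consider a family of attached solutions on this set, with common $U$, $\rho$, $c$ and common bounds on each $\|u-U\|_{G^2_{\rho,N}}$. There are $\ell,\rho'>0$, and for each $n$ there are $N$ and $C$, such that any two members satisfy, on $0\le x\le\ell$,
\begin{equation}\label{Lip}
\|u-u'\|_{G^2_{\rho',n}}\le C\big(\|u_0-u_0'\|_{G^2_{\rho,N}}+\|g-g'\|_{G^2_{\rho,N}}\big).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Let $T>0$, let $I\supset[0,T]$ be an open interval, and let $U,g\in\cG$ for $(t,x)\in I\times[0,L_0]$. Assume that $u_{\rm in}$ and $u_0$ are the traces of an attached flow on $I\times[0,L_0]\times\R_+$ which satisfies the equation to infinite order on $\{t=0\}$ and on $\{x=0,\ t\ge0\}$. Then, for some $L>0$, the mixed problem has a unique attached solution on $[0,T]\times[0,L]\times\R_+$.
\end{theorem}

\begin{theorem}\label{thm3}
There is a family as in Theorem \ref{thm1}, with $U=1$ and $L=1$, consisting of a shear flow $u^*$ and a sequence $u^\om$, with the following property. For all $s>2$, $\rho,\ell\in(0,1]$ and $N$, taking norms on $0\le x\le\ell$,
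\[
\frac{\|u^\om-u^*\|_{L^\infty}}{\|u_0^\om-u^*\|_{G^s_{\rho,N}}+\|g^\om-g^*\|_{G^s_{\rho,N}}}\longrightarrow\infty\qquad\text{as }\om\to\infty.
\]
\end{theorem}

\begin{remark}\label{rem}
(1) Compatibility restricts only the Taylor series of $u_0$ at $y=0$, see Lemma \ref{lem:Taylor}. Given $U$, $g$ and a positive wall shear $\pa_yu(t,x,0)\in\cG$, the equation determines a formal series in $y$. Any attached $u_0$ having this series at $x=0$ is compatible.

(2) The hypothesis of Theorem \ref{thm2} also requires regularity of $u_{\rm in}$, because the time derivatives generated by the equation at $t=0$ must obey Gevrey bounds. It holds when $u_{\rm in}$ is a steady attached solution and $U,g,u_0$ are any compatible data as above that coincide with the steady ones for $t\le0$. Such a disturbance cannot be analytic in time.

(3) Theorem \ref{thm3} uses a body force and concerns the estimate \eqref{Lip}. We do not prove nonexistence for $s>2$.
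\end{remark}

The proof has four ingredients.
\begin{itemize}
\item[1.] Good unknowns. We reduce the linearized equation to a system for two unknowns $q,h$, a version of the auxiliary functions of \cite{DG,LMY}. Under a shrinking Gevrey weight, we measure them with tangential regularities half a derivative apart, as is done for other unknowns in \cite{CWZ}.

\item[2.] Hypoellipticity at the wall. A Gevrey radius that shrinks in $x$ produces the damping $u|D_t|^{1/2}$, which vanishes at $y=0$. The commutator of the weight with $u\pa_x$ has size $|D_t|^{1/2}$ and does not vanish there. This difficulty is absent from the Cauchy problem. Since $\pa_yu>0$ near the wall, we can recover the missing damping from an estimate of Kolmogorov type, compare \cite{B}.

\item[3.] Ellipticity away from the wall. The system contains $\pa_xq$, while the weight involves only $D_t$. Where $u\ge c$, the equation itself converts damping in $D_t$ into damping in $D_x$.

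\item[4.] Nash--Moser iteration. With the weight fixed, the linearized problem loses only finitely many derivatives, so Hamilton's theorem \cite{H} applies. A Nash--Moser scheme was used for monotonic flows in \cite{AWXY}.
\end{itemize}

We end with some notation. We write $Jf=\int_0^yf\,dy'$, so that $v=-Ju_x$, and
\[
D=\pa_t+u\pa_x+v\pa_y-\pa_y^2,\qquad P(u)=Du,\qquad P'(u)z=Dz+u_xz-u_yJz_x.
\]
The $L^2$ norm and product are $\|\cdot\|$ and $(\cdot,\cdot)$. A function is \emph{flat} on a set if all its derivatives vanish there. Cut-offs in $t$ are of Gevrey class $3/2$.

\section{Basic estimates for the weight}

Let $\I$ be $\T$ or $\R$, and set $\Omega=\I\times\R\times\R_+$ and $\Omega_L=\I\times[0,L]\times\R_+$. Let $\xi=(\om,k)$ be dual to $(t,x)$. We use the multipliers
\[
m=(\jp\om+y^2)^{1/2},\qquad \La=(\jp\xi+y^2)^{1/2}.
\]
They satisfy $\jp y\le m\le\La$, $|m_y|\le1$, $m_y|_{y=0}=0$, and
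\begin{equation}\label{m}
\begin{aligned}
|m(\om,y)-m(\om',y)|&\le\min\Big(|\om-\om'|^{1/2},\ \frac{|\om-\om'|}{m(\om',y)}\Big),\\
|m(\om,y)-m(\om',y')|&\le m(\om-\om',y)\qquad\text{for }y'\le y.
\end{aligned}
\end{equation}
For a smooth radius $\tau(x)\ge0$, define
\[
\|f\|_{\tau,n}=\|e^{\tau m}f\|_{H^n}+\|y^{2n}e^{\tau m}f\|\simeq\sum_{|\alpha|+l/2\le n}\|y^le^{\tau m}\pa^\alpha f\|.
\]
These norms obey the usual interpolation inequalities in $n$. We call $f$ \emph{regular} if they are all finite for some constant $\tau>0$. Regular functions belong to $\cG$, and the converse holds when the support in $t$ is compact.

A \emph{reference flow} is a function $\bu=\bar Ub+\tilde u\ge cb$ on $\Omega$, where $\bar U=\bar U(t,x)$ and $\tilde u|_{y=0}=0$, such that $(\bar U-1)e^{-y}$ and $\tilde u$ are regular, with radius $\rho<1$, and vanish for $|x|\ge1$. A flow of this form on $\Omega_L$ agrees near $x=0$ with a reference flow. Indeed, one applies Seeley's extension \cite{S} in $x$ and cuts off $\bu-b$.

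Fix a reference flow. Fix also $\psi\in C_c^\infty(-3,3)$ with $0\le\psi\le2$ and $\psi(s)=1-s/2$ on $[0,1]$. We shall choose, in this order, $\la$ large, $\tau_0$ small, $\delta$ small and $\ga$ large. Put
\[
\ell=\frac{\tau_0}{2\la},\qquad\tau(x)=\tau_0\psi(x/\ell),\qquad\Phi=\tau(x)m,\qquad\|f\|_n=\|f\|_{\tau,n},\qquad A^\Phi=e^\Phi Ae^{-\Phi}.
\]
Thus $\tau=\tau_0-\la x$ on $[0,\ell]$. Let $\bY$ be the space of real functions on $\Omega_\ell$, flat at $x=0$, with all norms $\|f\|_n$ finite. Let $\bX=\{f\in\bY:f|_{y=0}=0\}$. We extend $f\in\bY$ to $\Omega$ by zero for $x<0$, and for $x>\ell$ by applying to $e^\Phi f$ a Seeley extension supported in $x\le2\ell$. This is bounded in every norm.

Up to the end of Section \ref{sec:qh}, $r$ is a fixed large integer and
\[
u=\bu+w,\qquad w\in\bX,\qquad\|w\|_r<\delta,\qquad N_n=1+\|w\|_{n+r},\qquad\kappa=u/b\ge c/2.
\]
Constants $C,C_0,C_1\ge1$ depend only on $c$, $\rho$ and finitely many norms of $\bu$. The symbol $\lesssim$ allows further dependence on $\la$, $\tau_0$ and the order of the norms. It does not allow dependence on $\ga$ until $\ga$ has been fixed.

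For a coefficient $a$ with Fourier transform $\widehat a$ in $t$, let
\[
|a|_n=\sum_{|\alpha|\le n}\sup_{x,y}\int e^{\tau|\om|^{1/2}}|\widehat{\pa^\alpha a}|\,d\om,\qquad
|a|^*_n=\sum_{|\alpha|+l/2\le n+1}\sup_{x,y}\int y^le^{\tau m}|\widehat{\pa^\alpha a}|\,d\om.
\]
A term independent of $t$ contributes a Dirac mass. By \eqref{m} and Young's inequality,
\begin{equation}\label{prod}
\|af\|_n\lesssim\sum_{j\le n}|a|_j\|f\|_{n-j},\qquad\|aJf\|_n\lesssim\sum_{j\le n}|a|^*_j\|f\|_{n-j}.
\end{equation}
Sobolev embedding gives $|w|_n+|w|_n^*\lesssim\|w\|_{n+r}$ and
\begin{equation}\label{coef}
|a|_{n+4}\lesssim N_n\ \text{ for }a\in\mathcal A:=\{u,\kappa,\kappa_y,v/\jp y,u_x,u_{yy}\},\qquad|u_y|^*_{n+4}+|Du_y|^*_{n+4}\lesssim N_n.
\end{equation}
For these coefficients, interpolation bounds the sums in \eqref{prod} by $\|f\|_n+N_n\|f\|_0$.

Next consider operators given, after Fourier transform in $(t,x)$, by
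\[
\widehat{AF}(\xi,y)=\int\Theta(\xi,\zeta,y)\widehat F(\xi-\zeta,y)\,d\nu_y(\zeta),\qquad|\Theta|\le1,\quad\nu_y\ge0.
\]
Let $[A]_s$ be the infimum of $\sup_y\int\jp\zeta^sd\nu_y$ over such representations. These operators commute with functions of $y$. Since $\La(\xi)^2\le\La(\xi-\zeta)^2+|\zeta|$, the operator $\La^sA\La^{-s}$ is bounded on $L^2$ by $C_s[A]_{|s|/2}$. Finally, put
\[
Kh=2u_{yy}h-(Du_y)Jh.
\]

\begin{lemma}\label{lem:ker}
Let $\la\ge1$ and $0<\eta<1$. If $\tau_0$ and then $\delta$ are small enough, then for $a\in\mathcal A$ and $0\le s\le2n+1$,
\begin{gather}
[a^\Phi]_{n+2}\lesssim N_n,\qquad[(a^\Phi-a)m]_{1/2}\le\eta,\label{ker}\\
\|\La^sK^\Phi H\|\le C_1\|\La^sH\|+C_{s,\la,\tau_0}N_n\|H\|.\label{K}
\end{gather}
\end{lemma}

\begin{proof}
In the time frequency, $a^\Phi$ has the kernel $\widehat a(\om-\om',x,y)e^{\tau(x)d}$, where $d=m(\om,y)-m(\om',y)$. It is independent of $x$ for $|x|\ge1$. Subtract that value, take the Fourier transform in $x$ and integrate by parts. A derivative of the exponential costs at most $|d|\le|\om-\om'|^{1/2}$. Hence $[a^\Phi]_{n+2}\lesssim|a|_{n+4}\lesssim N_n$.

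The kernel of $(a^\Phi-a)m$ is $\widehat a\,(e^{\tau d}-1)m(\om',y)$, and $|d|\,m(\om',y)\le|\om-\om'|$. So the part coming from $w$ contributes $\lesssim\delta$. The part coming from $\bu$ is supported in $|x|\le3\ell$. For $j\le2$, its $j$-th derivative in $x$ is bounded by $\tau_0\ell^{-j}B(\om-\om')$, where $\int\jp\om B\le C$ once $\tau_0\ll\rho$. It therefore contributes at most
\[
C\int\jp k^{1/2}\frac{\tau_0\ell}{(1+\ell|k|)^2}\,dk\le C\tau_0\ell^{-1/2}=C(2\la\tau_0)^{1/2}.
\]
This proves \eqref{ker}.

The kernel of $((Du_y)J)^\Phi$ has the same form, with $d=m(\om,y)-m(\om',y')$ and $y'<y$, so that $|d|\le m(\om-\om',y)$. Write $e^{\tau d}=1+(e^{\tau d}-1)$ and repeat the two arguments with $|Du_y|^*$. Uniformly in $y'$, the kernel is dominated by $\jp y^{-2}d\nu_y$, where $\nu_y$ has mass at most $C$ and $\int(\jp\zeta+y^2)^{n+1}d\nu_y\lesssim N_n$. The operator $\jp y^{-2}J$ is bounded on $L^2$, and
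\[
\La(\xi,y)^s\le2\La(\xi-\zeta,y')^s+C_s(\jp\zeta+y^2)^{s/2}.
\]
This gives \eqref{K} for the nonlocal part of $K$. The local part follows from \eqref{ker} and the same inequality with $y'=y$ and without $y^2$.
\end{proof}

\begin{lemma}\label{lem:com}
Let $\sigma\in\{2n,2n+1\}$, $0\le\ep\le1$ and $\mathfrak p=\La^\sigma(1+\ep\La^2)^{-\sigma/2-1}$. Then $|\mathfrak p_y|\le C_\sigma\La^{-1}\mathfrak p$, and for $s\in\{0,-\frac12\}$,
\[
\|\La^s[\mathfrak p,A]\La^2F\|\le C_\sigma\big([A]_1\|\La^s\mathfrak pF\|+[A]_{n+2}\|F\|\big).
\]
\end{lemma}

\begin{proof}
The first bound is immediate. Let $\xi'=\xi-\zeta$. If $|\zeta|\le\La(\xi')^2/2$, then $\La$ and $\mathfrak p$ are comparable to their values at $\xi'$ along the segment, and $|\mathfrak p(\xi)-\mathfrak p(\xi')|\La(\xi')^2\le C_\sigma|\zeta|\mathfrak p(\xi')$. Otherwise the left side is at most $C_\sigma|\zeta|^{\sigma/2+1}$. Apply Young's inequality.
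\end{proof}

\section{The good unknowns}

We look for solutions of the linearized equation in the form $z=q-u_yJh$. The flow $u$ need not solve \eqref{Pr}.

\begin{lemma}\label{lem:id}
If $h_y|_{y=0}=0$ and $z=q-u_yJh$, then
\[
P'(u)z=(Dq+u_xq+Kh)-u_yJ(Dh+q_x).
\]
\end{lemma}

\begin{proof}
Let $A=Jh$. Since $u_x+v_y=0$,
\begin{equation}\label{A}
\pa_y(DA+u_xA)=Dh+\pa_x(u_yA)=Dh+q_x-z_x.
\end{equation}
At the wall, $DA+u_xA=-h_y=0$. Hence $DA+u_xA=J(Dh+q_x)-Jz_x$. Insert this into $D(u_yA)=u_yDA-Kh$.
\end{proof}

To solve $P'(u)z=f$, it is therefore enough to solve
\begin{equation}\label{sys}
\left\{\begin{aligned}
&Dq+u_xq+Kh=f,&&q|_{y=0}=0,\\
&Dh+q_x=0,&&h_y|_{y=0}=0.
\end{aligned}\right.
\end{equation}
The operator $K$ has tangential order zero. Going once around the system costs one derivative, so we need each inversion of $D$ to gain half a derivative, with a small constant.

\section{Hypoelliptic estimate of the model operator}

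Let $V$ be the space of functions on $\Omega$ with finite norm
\[
\|F\|_V^2=\|F_y\|^2+\ga\|\sqrt bF\|^2+\la\|\La^{1/2}F\|^2,
\]
either with the condition $F|_{y=0}=0$ or without it. Let $V'$ be its dual, with pivot $L^2$. Splitting the half-line at $y=\ga^{-1/3}$ gives
\begin{equation}\label{Hardy}
\|F\|^2\le C\ga^{-2/3}\big(\|F_y\|^2+\ga\|\sqrt bF\|^2\big).
\end{equation}
In particular,
\begin{equation}\label{dual}
\|F\|\le C\ga^{-1/3}\|F\|_V,\qquad\|G\|_{V'}\le C\ga^{-1/3}\|G\|,\qquad\|G\|_{V'}\le\la^{-1/2}\|\La^{-1/2}G\|.
\end{equation}
Define
\[
X=\pa_t+u\pa_x+v\pa_y,\qquad\cD_0=X+u(\la m+\ga)-\pa_y^2,\qquad\cW=\{F\in V:XF\in V'\}.
\]
Here $-\pa_y^2$ stands for the form $(F_y,\varphi_y)$, and tangential derivatives are taken by transposition. An operator is \emph{causal} if, for every $x_0$, it preserves the property of vanishing for $x<x_0$.

\begin{proposition}\label{prop:model}
There is $C_0$ such that, for all $\la\ge1$ and $\ga\ge\ga_0(\la)$, the operator $\cD_0:\cW\to V'$ has a causal inverse and
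\[
\|F\|_V\le C_0\|\cD_0F\|_{V'}.
\]
\end{proposition}

The energy method controls only
\[
\cE(F)=\|F_y\|^2+\ga\|\sqrt bF\|^2+\la\|(bm)^{1/2}F\|^2.
\]
The next two lemmas recover the rest of the norm. In both of them, $F\in\La^{-2}V$ and $Y=\|F\|_V+\|XF\|_{V'}$.

\begin{lemma}\label{lem:wall}
There is a cut-off $\chi(y)$, equal to $1$ near $0$ and depending only on $\bu$, such that $\|\chi F\|_{H^{1/3}}\le C_\la Y$.
\end{lemma}

\begin{proof}
On a strip $0\le y\le y_0$ we have $u_y\ge c/4$. There $(t,x,y)\mapsto(t,x,\eta)$, with $\eta=u$, is a diffeomorphism, and its image contains $\{0\le\eta\le\eta_0\}$ for some $\eta_0>0$. Choose $\chi$ so that $\chi F$ becomes a function $G$ supported in $\eta\le\eta_0/2$. For functions with this support, the $V$ norm is equivalent to
\[
\|\varphi\|_*=\|\varphi_\eta\|+\sqrt\ga\|\sqrt\eta\,\varphi\|+\|\varphi\|_{H^{1/4}},
\]
with constants depending on $\la$ but not on $\ga$. Since $X=\pa_t+\eta\pa_x+(Xu)\pa_\eta$, for such $\varphi$ we get
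\[
|((\pa_t+\eta\pa_x)G,\varphi)|\le C_\la Y\|\varphi\|_*.
\]
Take $\widehat\varphi=\theta\widehat G$, where
\[
\theta=\theta_0\big(\jp\xi^{-2/3}(\om+k\eta)\big),\qquad\theta_0(s)=\max(-1,\min(s,1)).
\]
Let $M=\|\jp\xi^{1/3}\widehat G\|$. Since $|\theta|\le1$ and $|\theta_\eta|\le\jp\xi^{1/3}$, we have $\|\varphi\|_*\le C_\la(Y+M)$. Therefore
\[
\iint\theta\,(\om+k\eta)|\widehat G|^2\,d\eta\,d\xi\le C_\la Y(Y+M).
\]
The integrand is nonnegative. It is at least $\jp\xi^{2/3}|\widehat G|^2$ outside the interval
\[
I_\xi=\{\eta\in[0,\eta_0]:|\om+k\eta|<\jp\xi^{2/3}\}.
\]
For large $\xi$, this interval is empty unless $|k|\ge|\xi|/C$. Thus $|I_\xi|\le C\jp\xi^{-1/3}$ for all $\xi$, and
\[
\jp\xi^{2/3}\int_{I_\xi}|\widehat G|^2d\eta\le C\jp\xi^{1/3}\|\widehat G\|_{L^2_\eta}\|\widehat G_\eta\|_{L^2_\eta}.
\]
Adding the two contributions gives $M^2\le C_\la Y(Y+M)$, so $M\le C_\la Y$. Together with the bound on $G_\eta$, this controls the $H^{1/3}$ norm, which is preserved up to a constant by the change of variables.
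\end{proof}

\begin{lemma}\label{lem:bulk}
For $G=(1-\chi)F$ and every $R\ge1$,
\[
\|\La^{1/2}G\|^2\le C\big(\|(bm)^{1/2}F\|^2+R^{-1/2}Y^2+R^{1/2}\|F\|Y\big).
\]
\end{lemma}

\begin{proof}
Let $\La_R=(R+\La^2)^{1/2}$, $B=\La_R^{-3/2}G_x$ and $\varphi=\La_R^{-3}G_x$. We pair $XG$ with $\varphi$. We have $u\ge1/C$ on the support of $B$, and $[\La_R^{-3/2},u]\pa_x$ is bounded on $L^2$ by the argument of Lemma \ref{lem:com}. Hence
\[
\re(uG_x,\varphi)\ge C^{-1}\|B\|^2-C\|G\|\|B\|.
\]
Next, $|\om|\La_R^{-3/2}\le m^{1/2}$, $\jp y|k|\La_R^{-3}\le1$ and $|k|\La_R^{-3}\le R^{-1/2}$. These give, respectively,
\[
|(G_t,\varphi)|\le\|m^{1/2}G\|\|B\|,\qquad|(vG_y,\varphi)|\le C\|G_y\|\|G\|,\qquad|(XG,\varphi)|\le CR^{-1/2}Y^2.
\]
So $\|B\|^2$ obeys the stated bound. It remains to note that $\La\le C(k^2\La_R^{-3}+m+R^{1/2})$, as one sees by separating $|k|\ge R+m^2$ from its complement.
\end{proof}

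\begin{proof}[Proof of Proposition \ref{prop:model}]
Let $F\in\La^{-2}V$. The field $X$ is divergence free and tangent to the wall, so $\re(XF,F)=0$. By \eqref{m}, $m^{1/2}[m^{1/2},u]$ is bounded on $L^2$. Therefore
\[
\re(umF,F)\ge\|\sqrt u\,m^{1/2}F\|^2-C\|F\|^2.
\]
For large $\ga$, \eqref{Hardy} then gives
\begin{equation}\label{en}
\cE(F)\le C\re(\cD_0F,F).
\end{equation}
We also have $\|\La^{1/2}\chi F\|^2\le C\|\chi F\|_{H^{1/3}}^{3/2}\|F\|^{1/2}$. The two lemmas and \eqref{dual} yield
\[
\|F\|_V^2\le C\cE(F)+\big(C\la R^{-1/2}+C_{\la,R}\ga^{-1/6}\big)Y^2.
\]
Moreover $Y\le\|\cD_0F\|_{V'}+C\|F\|_V$. Choosing $R$ and then $\ga$ large proves the estimate. The same proof applies to $\cD_0^*=-X+(\la m+\ga)u-\pa_y^2$.

Let $\mathfrak p=(1+\ep\La^2)^{-1}$. By Lemma \ref{lem:com}, $[\mathfrak p,X]$ is bounded from $V$ to $L^2$ uniformly in $\ep$. It tends strongly to zero as $\ep\to0$, because it does so on the dense subspace $\La^{-2}V$. Thus $\La^{-2}V$ is dense in $\cW$, and all the estimates extend to $\cW$. In particular $\cD_0$ is injective with closed range. If $\varphi\in V$ annihilates the range, then $\cD_0^*\varphi=0$. Hence $\varphi\in\cW$ and $\varphi=0$.

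Finally, suppose that $\cD_0F=0$ for $x<x_0$. Let $\theta(x)\ge0$ be smooth, bounded, nonincreasing and supported in $x<x_0$, with $\theta'$ compactly supported. Then \eqref{en} gives $\cE(\theta F)\le C(u\theta'F,\theta F)\le0$. So $F=0$ for $x<x_0$.
\end{proof}

\section{Gevrey estimate of the scalar operator}

Let $E=e^{\Phi-\ga x}$ and $Z=\pa_x+\la m+\ga$. On $0\le x\le\ell$ we have $E\pa_xE^{-1}=Z$, and $EDE^{-1}$ coincides with
\[
\cD=\pa_t+u^\Phi Z+v^\Phi(\pa_y-\Phi_y)-(\pa_y-\Phi_y)^2.
\]
We use this formula to define $\cD$ on all of $\Omega$. The last term stands for the form $((\pa_y-\Phi_y)F,(\pa_y+\Phi_y)\varphi)$. When $V$ carries the Dirichlet condition, we add $(u_x)^\Phi$ to $\cD$. In the other case the natural boundary condition is $F_y=0$, since $\Phi_y=0$ at the wall.

\begin{proposition}\label{prop:scalar}
Let $\la\ge1$. If $\tau_0$ and then $\delta$ are small enough, and $\ga\ge\ga_0(\la)$, then in both cases $\cD$ has a causal inverse $S:V'\to V$ of norm at most $2C_0$. For $\sigma\in\{2n,2n+1\}$,
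\begin{equation}\label{S}
\|\La^\sigma SG\|_V\le4C_0\|\La^\sigma G\|_{V'}+C_{\sigma,\la,\tau_0}N_n\|G\|_{V'}.
\end{equation}
\end{proposition}

We compare $\cD$ with $\cD_0$, and then commute it with powers of $\La$.

\begin{lemma}\label{lem:pert}
With $\eta$ as in Lemma \ref{lem:ker}, every $F\in\cW$ satisfies
\[
\|(\cD-\cD_0)F\|_{V'}\le C(\eta+\tau_0+\ga^{-2/3})\|\cD_0F\|_{V'}.
\]
\end{lemma}

\begin{proof}
The main term is $(u^\Phi-u)ZF$. Since $u=b\kappa$, we have $u^\Phi-u=Ru$ with $R=(\kappa^\Phi-\kappa)\kappa^{-1}$. The definition of $\cD_0$ gives
\begin{equation}\label{R}
(u^\Phi-u)ZF=R(\cD_0F+F_{yy})-(Rm)m^{-1}F_t-(Rm)m^{-1}vF_y.
\end{equation}
Write $Rm=(\kappa^\Phi-\kappa)m\cdot m^{-1}\kappa^{-1}m$. By \eqref{ker} and \eqref{m}, $[Rm]_{1/2}+[R]_{1/2}\le C\eta$. Moreover,
\[
\pa_y(\kappa^\Phi-\kappa)=(\kappa_y)^\Phi-\kappa_y+[\Phi_y,\kappa^\Phi],\qquad|\Phi_y|\le2\tau_0,
\]
so $\pa_yR$ is $O(\eta+\tau_0)$ on $L^2$. As $R$ commutes with $\sqrt b$, its adjoint is $O(\eta+\tau_0)$ on $V$, uniformly in $\la$ and $\ga$. Hence $R$ is $O(\eta+\tau_0)$ on $V'$, which bounds the first term in \eqref{R}.

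The second term is at most $C\eta\|\La^{1/2}F\|$ in $V'$, because $|\om|/m\le\La$. The third term and $(v^\Phi-v)F_y$ are at most $C\eta\|F_y\|$ in $L^2$, because $\jp y\le m$. Next,
\[
|(v^\Phi\Phi_yF,\varphi)|\le C\tau_0\|\jp y^{1/2}F\|\|\jp y^{1/2}\varphi\|\le C\tau_0\|F\|_V\|\varphi\|_V.
\]
The two second order forms differ by $O(\tau_0)$, and $(u_x)^\Phi$ is $O(\ga^{-2/3})$ from $V$ to $V'$ by \eqref{dual}. Proposition \ref{prop:model} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:comD}
For $\mathfrak p$ as in Lemma \ref{lem:com}, uniformly in $\ep$ and $\ga$,
\[
\|[\mathfrak p,\cD]F\|_{V'}\lesssim\|\La^{-1}\mathfrak pF\|_V+N_n\|F\|_V.
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:com} and \eqref{ker}. The case $s=-\frac12$ bounds $[\mathfrak p,u^\Phi](\pa_x+\la m)F$ and $[\mathfrak p,(u_x)^\Phi]F$. For the term with $\ga$, we have
\[
\ga\|[\mathfrak p,u^\Phi]F\|_{V'}\le\sqrt\ga\,\|[\mathfrak p,\kappa^\Phi]\sqrt bF\|,
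\]
and the case $s=0$ applies. Now let $B=[\mathfrak p,\pa_y-\Phi_y]=-\mathfrak p_y-[\mathfrak p,\Phi_y]$. It satisfies
\[
\|BF\|\lesssim\|\La^{-1}\mathfrak pF\|+\|F\|,\qquad\|\La^{-1/2}\jp yBF\|\lesssim\|\La^{-1/2}\mathfrak pF\|+\|F\|.
\]
The drift contributes $[\mathfrak p,(v/\jp y)^\Phi]\jp y(\pa_y-\Phi_y)F+v^\Phi BF$. The second order term contributes the form
\[
(BF,(\pa_y+\Phi_y)\varphi)-(B(\pa_y-\Phi_y)F,\varphi).
\]
Since $\jp y\le\La$, all these terms have the stated bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scalar}]
By Lemma \ref{lem:pert}, a Neumann series gives $S$. It is causal because $\cD-\cD_0$ is local in $x$. Let $F=SG$. For $\ep>0$ we have $\mathfrak pF\in\La^{-2}V\subset\cW$, so
\[
\|\mathfrak pF\|_V\le2C_0\big(\|\mathfrak pG\|_{V'}+\|[\mathfrak p,\cD]F\|_{V'}\big).
\]
For every $\mu>0$, we have $\La^{-1}\mathfrak p\le\mu\mathfrak p+C_{\mu,\sigma}$. Thus the first term in Lemma \ref{lem:comD} can be absorbed, up to a multiple of $\|F\|_V$. Letting $\ep\to0$ proves \eqref{S} when $G\in\La^{-\sigma}V'$.
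\end{proof}

\section{Gevrey estimate of $(q,h)$}\label{sec:qh}

\begin{proposition}\label{prop:sys}
Let $\la^2=128C_0^2C_1$, and let $\tau_0$ and then $\delta$ be small enough. For every $f\in\bY$, the system \eqref{sys} has a unique solution $(q,h)\in\bX\times\bY$. The function $z=q-u_yJh\in\bX$ solves $P'(u)z=f$, and
\begin{equation}\label{tame}
\|q\|_n+\|h\|_n+\|z\|_n\lesssim\|f\|_{n+1}+N_n\|f\|_1.
\end{equation}
If $\I=\R$ and $f=0$ for $t<t_0$, then $q=h=0$ for $t<t_0$.
\end{proposition}

Let $S_D$ and $S_N$ be the Dirichlet and Neumann inverses of Proposition \ref{prop:scalar}. For $Q=Eq$ and $H=Eh$, the system becomes
\begin{equation}\label{fix}
Q=S_D(Ef-K^\Phi H),\qquad H=\cK H-S_NZS_DEf,\qquad\cK=S_NZS_DK^\Phi.
\end{equation}
We solve it on $\Omega$ and then restrict to $\Omega_\ell$.

\begin{lemma}\label{lem:loop}
If $\ga$ is large enough, then $\|\cK H\|_V\le\frac12\|H\|_V$, and for every $n$,
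\[
\|\La^{2n}\cK H\|_V\le\tfrac12\|\La^{2n}H\|_V+C_{n,\la,\tau_0,\ga}N_n\|H\|_V.
\]
\end{lemma}

\begin{proof}
Let $Q=S_DK^\Phi H$ and $\sigma=2n$. By \eqref{dual}, \eqref{K} and \eqref{S},
\begin{align*}
\|Q\|_V&\lesssim\ga^{-2/3}\|H\|_V,\\
\|\La^{\sigma+1}Q\|_V&\le4C_0C_1\la^{-1}\|\La^\sigma H\|_V+C_{n,\la,\tau_0}N_n\ga^{-1/3}\|H\|_V.
\end{align*}
Treating the three terms of $Z$ separately, we also get
\[
\|\La^\sigma ZQ\|_{V'}\le\la^{-1}\|\La^{\sigma+1}Q\|_V+C\ga^{1/3}\|\La^\sigma Q\|_V.
\]
For $n=0$ these bounds give $\|\cK H\|_V\le(\frac14+C_{\la,\tau_0}\ga^{-1/3})\|H\|_V$. We now fix $\ga$ so that this factor is at most $\frac12$. For $n\ge1$, interpolation gives
\[
C\ga^{1/3}\|\La^\sigma Q\|_V\le\la^{-1}\|\La^{\sigma+1}Q\|_V+C_{n,\la,\ga}\|Q\|_V.
\]
Apply \eqref{S} to $S_N$. The coefficient of $\|\La^\sigma H\|_V$ is then $32C_0^2C_1\la^{-2}=\frac14$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sys}]
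{\bf Step 1.} Existence. By Lemma \ref{lem:loop},
\[
\|\La^{2n}\cK^jH\|_V\lesssim(1+j)2^{-j}\big(\|\La^{2n}H\|_V+N_n\|H\|_V\big).
\]
So the Neumann series for \eqref{fix} converges in all these norms, and \eqref{S} gives
\begin{equation}\label{tan}
\|\La^{2n}Q\|_V+\|\La^{2n}H\|_V\lesssim\|f\|_{n+1}+N_n\|f\|_1.
\end{equation}
By causality, $Q=H=0$ for $x<0$. On $\Omega_\ell$ we obtain a solution of \eqref{sys}.

{\bf Step 2.} Normal derivatives. Let $W=(q,h)$. The system expresses $W_{yy}$ through $f$, $W_t$, $W_x$, $vW_y$, $W$ and $(Du_y)Jh$. By induction on the number of normal derivatives, every $\|W\|_n$ is finite. For $n\ge2$, \eqref{prod} and \eqref{coef} give
\[
\|W_{yy}\|_{n-2}\lesssim\|f\|_{n-2}+\|W\|_{n-1}+\|\jp yW_y\|_{n-2}+N_{n-2}\|W\|_2.
\]
For any $\mu>0$, interpolation bounds the last three terms by $\mu\|W\|_n+C_\mu N_n\|W\|_0$. The $H^n$ norm is controlled by the pure derivatives, so
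\[
\|W\|_n\lesssim\|\La^{2n}(Q,H)\|+\|W_{yy}\|_{n-2}+\|W\|_{n-1}.
\]
With \eqref{tan}, this proves \eqref{tame} for $W$. The claims on $z$ follow from \eqref{prod} and Lemma \ref{lem:id}.

{\bf Step 3.} Uniqueness. Extend a solution of the homogeneous system to $\Omega$. Then $(Q,H)$ solves the conjugated system with sources that vanish for $x<\ell$. Since $S_D$, $S_N$ and $(1-\cK)^{-1}$ are causal, $(Q,H)=0$ for $x<\ell$.

{\bf Step 4.} Support in time. On $\Omega_\ell$, each term of the Neumann series solves a scalar problem for $D$ or $D+u_x$, with zero inflow. Suppose that its source vanishes for $t<t_0$, and call the solution $\phi$. Multiply the equation by $\theta(t)^2e^{-2\beta x}\phi$, where $\theta\ge0$ is bounded, nonincreasing and supported in $t<t_0$. For $\tilde\phi=\theta e^{-\beta x}\phi$ we get
\[
\|\tilde\phi_y\|^2+\beta\|\sqrt u\,\tilde\phi\|^2\le C\|\tilde\phi\|^2.
\]
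By \eqref{Hardy}, $\tilde\phi=0$ for large $\beta$. Since $K$ is local in $t$, every term vanishes for $t<t_0$.
\end{proof}

It remains to see that the good unknowns capture every solution.

\begin{proposition}\label{prop:uniq}
Let $u=\bar Ub+\tilde u\ge cb$ on $\Omega_L$, where $(\bar U-1)e^{-y}$ and $\tilde u$ are regular and $\tilde u|_{y=0}=0$. Let $z$ be regular, flat at $x=0$ and zero at $y=0$. If $P'(u)z=0$, then $z=0$. If $\I=\R$ and $P'(u)z=0$ for $t<t_0$, then $z=0$ for $t<t_0$.
\end{proposition}

\begin{proof}
Near $x=0$, take $u$ as the reference flow, with $w=0$. Solve
\[
\alpha_t+\bar U\alpha_x+\bar U_x\alpha=-\int_0^\infty z_x\,dy,\qquad\alpha|_{x=0}=0
\]
along characteristics. Gevrey classes are stable under flows and composition, so $\alpha e^{-y}$ is regular. It is also flat at $x=0$. By the choice of $\alpha$, the function
\[
f_1=-Jz_x-(D+u_x)(\alpha b)
\]
decays exponentially in $y$ and is regular. For small $\tau_0$, the functions $z$, $\alpha e^{-y}$ and $f_1$ belong to $\bY$. Proposition \ref{prop:scalar} and Step 2 above give $A_1\in\bX$ with $(D+u_x)A_1=f_1$.

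Put $A=\alpha b+A_1$, $h=A_y$ and $q=z+u_yA$. Then $(q,h)\in\bX\times\bY$ and $(D+u_x)A=-Jz_x$. At the wall this equation reads $h_y=0$, and by \eqref{A} its derivative is $Dh+q_x=0$. By Lemma \ref{lem:id}, $(q,h)$ solves \eqref{sys} with $f=P'(u)z$. Proposition \ref{prop:sys} now gives both claims on $[0,\ell]$.

To reach $x=L$, restart at the largest $x_1$ up to which the claim holds. For the second claim, first multiply $z$ by a cut-off $\theta(t)$ equal to $1$ for $t\le t_0-2\ep$ and to $0$ for $t\ge t_0-\ep$. Then $\theta z$ is flat at $x_1$, and $P'(u)(\theta z)=0$ for $t<t_0-2\ep$. As $\theta$ is of class $3/2$, the radius of $\theta z$, and hence $\ell$, can be taken independent of $\ep$. Let $\ep\to0$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We first solve the nonlinear equation up to a small flat source.

\begin{proposition}\label{prop:NM}
Let $\bu$ be a reference flow, and let $\bar f$ be regular and flat at $x=0$. There are $L>0$ and a regular function $w$ on $\Omega_L$, flat at $x=0$ and zero at $y=0$, such that
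\[
\bu+w\ge cb/2,\qquad P(\bu+w)-P(\bu)=-\bar f\quad\text{on }\Omega_L.
\]
\end{proposition}

\begin{proof}
We use the following form of the Nash--Moser theorem \cite[Theorems II.3.1.1 and III.1.1.1]{H}. Let $\cP$ be a smooth tame map from an open subset of a tame Fr\'echet space into another such space. Suppose that $\cP'(w)$ is invertible at every point, and that $(w,f)\mapsto\cP'(w)^{-1}f$ is continuous and tame. Then $\cP$ maps a neighborhood of each $w$ onto a neighborhood of $\cP(w)$.

Choose $\tau_0$ so small that $\bar f\in\bY$. The spaces $\bX$ and $\bY$ are tame. Indeed, after multiplication by $e^\Phi$, the grading is $\|F\|_{H^n}+\|y^{2n}F\|$. On $\I\times\R^2$ it is equivalent to $\|(1-\Delta+y^4)^{n/2}F\|$, which defines a tame space by spectral decomposition. Seeley extensions show that the functions on $\{x\le\ell,\ y\ge0\}$ form a tame direct summand. Subtracting a Seeley extension of $F|_{x\le0}$ projects tamely onto those vanishing for $x\le0$. Subtracting $e^{-y}F|_{y=0}$ then imposes the wall condition. Tame direct summands of tame spaces are tame.

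On $\{w\in\bX:\|w\|_r<\delta\}$, consider
\[
\cP(w)=P(\bu+w)-P(\bu)=P'(\bu)w+ww_x-w_yJw_x.
\]
By \eqref{prod} and interpolation, its linear and bilinear parts are tame. So $\cP$ is a smooth tame map into $\bY$. By Propositions \ref{prop:sys} and \ref{prop:uniq}, $\cP'(w)$ is invertible, and its inverse is tame by \eqref{tame}. Continuity follows from \eqref{tame} and
\[
\cP'(w)^{-1}-\cP'(w')^{-1}=\cP'(w)^{-1}\big(\cP'(w')-\cP'(w)\big)\cP'(w')^{-1}.
\]
Hence the range of $\cP$ contains a neighborhood of $0$. Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[0,1]$. Since $\bar f$ is flat, $\chi(x/L)\bar f\to0$ in $\bY$ as $L\to0$. For small $L$ we can therefore solve $\cP(w)=-\chi(x/L)\bar f$.
\end{proof}

The reference flow comes from the formal series.

\begin{lemma}\label{lem:Taylor}
For an attached profile $u_0$, compatibility depends only on the Taylor series of $u_0$ at $y=0$. When it holds, the coefficients $u_j$ are unique, and the functions $u_j-\pa_x^jU|_{x=0}$ belong to $\cG$ with a common $\rho$.
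\end{lemma}

\begin{proof}
Applying $\pa_x^j$ to the equation at $x=0$ gives
\[
u_0u_{j+1}-\pa_yu_0\,Ju_{j+1}=R_j,
\]
where $R_j$ is determined by $U$, $g$ and $u_0,\dots,u_j$. If $u_{j+1}$ vanishes at the wall, then $R_j=O(y^2)$. Conversely, if $R_j=O(y^2)$, the only solution vanishing at the wall is
\begin{equation}\label{rec}
u_{j+1}=\frac{R_j}{u_0}+\pa_yu_0\,J\Big(\frac{R_j}{u_0^2}\Big).
\end{equation}
So compatibility means that $R_j=\pa_yR_j=0$ at $y=0$ for every $j$. By \eqref{rec}, these conditions involve only Taylor series at the wall.

Since $u_0/b\ge c$, the function $b/u_0$ is of Gevrey class $2$ in $t$, uniformly in $y$, with some fixed radius. By induction and the relation between $p$ and $U$, the difference $R_j-U\pa_x^{j+1}U$ decays exponentially in $y$. Each step of \eqref{rec} costs finitely many derivatives and powers of $y$. It therefore preserves a sufficiently small fixed radius in the norms $\|\cdot\|_{\tau,n}$.
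\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{lem:Taylor} and Borel's construction, there is $\tilde u\in\cG$, vanishing at the wall, such that $\bu=Ub+\tilde u$ has the Taylor coefficients $u_j$ at $x=0$. For small $x$ this flow is attached, and $\bar f=P(\bu)+\pa_xp-g$ is regular and flat at $x=0$. Proposition \ref{prop:NM} gives the solution $\bu+w$.

Let $u,u'$ be two attached solutions with the same $U$, and let $z=u-u'$. Since $P$ is quadratic,
\begin{equation}\label{mean}
P'\Big(\frac{u+u'}2\Big)z=g-g'.
\end{equation}
If the data agree, then $z$ is flat at $x=0$ by Lemma \ref{lem:Taylor}, and $z=0$ by Proposition \ref{prop:uniq}.

To prove \eqref{Lip}, use the mean as the reference flow, with $w=0$. All constants are uniform over the family. By \eqref{mean}, the coefficients $z_j=\pa_x^jz|_{x=0}$ satisfy a linear recursion of the form \eqref{rec}. So they are bounded, with a fixed radius, by the right side of \eqref{Lip}. Let
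\[
z^\flat=z-\sum_{j\le M}\frac{x^j}{j!}z_j.
\]
Then $(1-\chi(x/\ep))z^\flat$ belongs to $\bX$ and converges to $z^\flat$ in $\|\cdot\|_M$ as $\ep\to0$. By Proposition \ref{prop:uniq}, the estimate \eqref{tame} applies to every element of $\bX$. For $M=n+4$ it therefore applies to $z^\flat$. Together with \eqref{mean} and Sobolev embedding, this gives \eqref{Lip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\I=\R$, and let $\bu$ be the flow in the hypothesis. Let $\theta,\theta_1\in C_c^\infty(I)$ be cut-offs with $\theta_1=1$ on $[0,T]$ and $\theta=1$ on the support of $\theta_1$. The function
\[
\bar f=\theta_1(t)\mathbf 1_{t\ge0}\big(P(\bu)+\pa_xp-g\big)
\]
is regular, because the bracket is flat at $t=0$. It is also flat at $x=0$. Replace $\bu$ by $b+\theta(\bu-b)$ and apply Proposition \ref{prop:NM}. Then $P'(\bu+w/2)w=-\bar f$ vanishes for $t<0$, so $w=0$ for $t\le0$ by Proposition \ref{prop:uniq}. Thus $\bu+w$ solves the mixed problem.

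Now let $u,u'$ be two attached solutions. The equation determines their Taylor coefficients at $t=0$ and at $x=0$. So both extend in $\cG$ by $\bu$ for $t<0$, and $z=u-u'$ is flat at $x=0$ and vanishes for $t\le0$. Given $T'<T$, multiply $z$ by a cut-off equal to $1$ for $t\le T'$ and to $0$ near $T$. Cut off the mean flow to $b$ outside a larger compact time interval. By \eqref{mean} and Proposition \ref{prop:uniq}, $z=0$ for $t<T'$.
\end{proof}

In the situation of Remark \ref{rem}(2), let $u^\flat$ be the steady solution and $U^\flat$ its outer flow. The hypothesis of Theorem \ref{thm2} is satisfied by $u^\flat+(U-U^\flat)b$ plus a Borel sum which corrects the Taylor coefficients at $x=0$. Both added terms vanish for $t\le0$.

\section{Note on Gevrey classes beyond 2}

We prove Theorem \ref{thm3}. The instability is that of \cite{CHT,GD,GN}, and its link with the harmonic oscillator is developed in \cite{DK}. In the unknowns $(q,h)$ the mode is a Gaussian. We need an exponentially small error, which requires one correction.

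Let $u^*(y)$ be attached, with $u^*=2-(y-2)^2$ on $[1,3]$, $u^*\le\frac32$ on $[3,\infty)$ and $u^*=1$ on $[4,\infty)$. It solves \eqref{Pr} with $g^*=-u^*_{yy}$. For a large integer $\om$, put
\[
\alpha=\frac{-1+\sqrt{1+8i\om}}4=\frac{1+i}2\sqrt\om+O(1),\qquad\sigma=-\alpha^2.
\]
Then $i\om=2\alpha^2+\alpha$ and $\re\sigma=\frac12\re\alpha=\frac14\sqrt\om+O(1)$. On profiles multiplied by $e^{i\om t+\sigma x}$, the operators around $u^*$ become
\[
D=\alpha+\alpha^2(2-u^*)-\pa_y^2,\qquad K=2u^*_{yy}+u^*_{yyy}J.
\]
We call a profile \emph{negligible} if it is supported in $[1,4]$ and each of its derivatives is $O(e^{-c\sqrt\om})$, with one fixed $c>0$.

The Gaussian $G=e^{-\alpha(y-2)^2/2}$ satisfies $DG=2\alpha G$ on $[1,3]$. Let $q_1=\chi_1G$ and $h_1=\alpha q_1/2$, where $\chi_1\in C_c^\infty(1,3)$ equals $1$ on $[\frac74,\frac94]$. Up to negligible terms,
\[
Dq_1+Kh_1=\mathbf 1_{y\ge3}\,u^*_{yyy}\,a,\qquad Dh_1+\sigma q_1=0,\qquad a=\int h_1\,dy=O(\sqrt\om).
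\]
We remove this source by solving on $(\frac94,\infty)$, with Dirichlet conditions. There $2-u^*\ge\frac1{16}$, so
\[
\re\big(e^{-i\pi/4}(Df,f)\big)\ge c\big(\om\|f\|^2+\|f_y\|^2\big).
\]
This coercivity survives conjugation by $W=\exp(y+\beta\sqrt\om\,(3-y)_+)$ for small $\beta>0$. By the Lax--Milgram theorem, $\|WD^{-1}f\|\le C\om^{-1}\|Wf\|$. Since $|\sigma|\le C\om$, a contraction argument solves
\[
Dq_2+2u^*_{yy}h_2+u^*_{yyy}\int_{9/4}^yh_2\,dy'=-u^*_{yyy}\,a,\qquad Dh_2+\sigma q_2=0,
\]
with $\|W(q_2,h_2)\|\le C$. By the equations, each derivative costs only a power of $\om$. Hence $q_2$, $h_2$ and their derivatives are exponentially small on $[\frac94,\frac52]$.

Let $\chi_2=0$ near $[0,\frac94]$ and $\chi_2=1$ on $[\frac52,\infty)$. Then $(q,h)=(q_1,h_1)+\chi_2(q_2,h_2)$ solves the homogeneous system \eqref{sys} up to negligible terms. Set $z=q-u^*_yJh$. By Lemma \ref{lem:id}, $P'(u^*)z$ is negligible. Moreover,
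\[
z=0\ \text{ on }[0,1],\qquad z(2)=1,\qquad|\pa_y^jz|\le C_j\om^{C_j}e^{-y}.
\]

Now define, for $0\le x\le1$,
\[
u^\om=u^*+e^{-\sqrt\om}\re\big(e^{i\om t+\sigma x}z\big),\qquad g^\om=P(u^\om),
\]
and let $\mu_\ell=e^{-\sqrt\om+\ell\re\sigma}\le e^{-\sqrt\om/2}$. Since $\sup_j(\rho\om)^j/(j!)^s\le e^{s(\rho\om)^{1/s}}$, we have $\|u^\om-u^*\|_{G^2_{\rho,N}}\to0$ for $\rho<\frac1{16}$ and every $N$. So for large $\om$ these flows form a family as in Theorem \ref{thm1}. On $0\le x\le\ell$ we have $\|u^\om-u^*\|_{L^\infty}\ge\mu_\ell$, whereas
\[
\|u_0^\om-u^*\|_{G^s_{\rho,N}}+\|g^\om-g^*\|_{G^s_{\rho,N}}\le C_N\om^{C_N}e^{C_s\om^{1/s}}\big(e^{-\sqrt\om}+\mu_\ell e^{-c\sqrt\om}+\mu_\ell^2\big).
\]
The three terms come from the inflow, the linear error and the quadratic term. For $s>2$ the right side is $o(\mu_\ell)$. This proves Theorem \ref{thm3}.\qed

\end{document}
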